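\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\OO}{\mathscr O}
\newcommand{\FF}{\mathscr F}
\newcommand{\PP}{\mathscr P}
\newcommand{\LL}{\mathscr L}
\newcommand{\RR}{\mathscr R}
\newcommand{\NN}{\mathscr N}
\newcommand{\BB}{\mathscr B}
\newcommand{\HH}{\mathbf H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title[CM elliptic curves in anticyclotomic towers]{On the ranks of CM elliptic curves in anticyclotomic towers over arbitrary number fields, at supersingular primes}
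\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be a CM elliptic curve, $K$ an imaginary quadratic field, and $p$ a prime inert both in $K$ and in the CM field. We bound the Mordell--Weil groups of $E$ along the anticyclotomic $\Z_p$-extension of $K$, after base change to an arbitrary number field. For every irreducible Artin representation $\rho$ and almost all anticyclotomic characters $\chi$, the twist $\rho\otimes\chi$ occurs at most once, and it does not occur unless $\rho$ is conjugate-orthogonal. The proof rests on signed local conditions over arbitrarily ramified fields and on the $p$-adic analytic subgroup theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $E$ be an elliptic curve over $\Q$, let $K$ be an imaginary quadratic field, and let $K_\infty=\bigcup K_n$ be its anticyclotomic $\Z_p$-extension. The rank of $E(K_n)$ can be unbounded, and Mazur \cite{Ma} predicted that its growth is governed by root numbers. The same question arises for $E(FK_n)$, where $F$ is any number field. These groups decompose according to twists $\rho\otimes\chi$, with $\rho$ in a finite set of Artin representations and $\chi$ a character of $\Gal(K_\infty/K)$. One expects (cf.\ \cite{CFKS}) that, with finitely many exceptions, such a twist occurs only when a functional equation forces it to, and then only once. For ring class characters $\rho$ this is accessible through Heegner points and non-vanishing theorems for $L$-values. For general $\rho$ neither tool is available.

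In this paper we prove the expected upper bound for every $\rho$, when $E$ has complex multiplication and $p$ is a supersingular prime inert in $K$.

The proof uses no $L$-functions, and has a local and a global part. The local part interpolates the points of $E$ along the anticyclotomic tower over an arbitrary $p$-adic field. It implies that the anticyclotomic $p$-adic height vanishes on all new points of high level. The global part is a transcendence argument, which shows that such vanishing can only come from a symmetry.

\subsection{Minimal growth of ranks}
Suppose from now on that $E/\Q$ has complex multiplication by an imaginary quadratic field $K'$, which may or may not equal $K$. Put $B:=KK'$, and let $c\in G_\Q$ be a complex conjugation.

\subsubsection*{Assumption} Our only hypothesis is that
\begin{equation}\label{inert}
\text{$p$ is inert in $K$ and in $K'$.}
\end{equation}
We allow $p=2$, and $E$ may have bad reduction at $p$.

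\subsubsection*{Multiplicities} Let $\vartheta$ be a square root of the discriminant of $K'$, and let $[\vartheta]\in{\rm End}^0(E_{\Qb})$ act on $\Lie E$ by $\vartheta$. Then
$$M:=E(\Qb)\otimes_\Z\Qb=M^+\oplus M^-,$$
where $[\vartheta]$ acts on $M^\pm$ by $\pm\vartheta$. The group $G_\Q$ acts through the first factor. Its subgroup $G_{K'}$ preserves the two summands, and $c$ exchanges them. For an Artin representation $\rho$ of $G_B$ over $\Qb$, put
$$m(\rho):=\dim\Hom_{G_B}(\rho,M^+).$$
We call $\rho$ \emph{conjugate-orthogonal} if it carries a non-degenerate symmetric bilinear form with $(\rho(g)x,\rho(cgc)y)=(x,y)$ for all $g\in G_B$.

\begin{thm}\label{A}
Assume \eqref{inert}, and let $\rho$ be an irreducible Artin representation of $G_B$. For almost all finite-order characters $\chi$ of $\Gal(K_\infty/K)$,
$$m(\rho\otimes\chi)\le\begin{cases}1&\text{if $\rho$ is conjugate-orthogonal,}\\ 0&\text{otherwise.}\end{cases}$$
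\end{thm}

Throughout, ``almost all'' means all but finitely many. There is no condition on the dimension, the image or the ramification of $\rho$. The theorem is only an upper bound. We do not construct points when the root number is $-1$, nor exclude the one remaining copy when it is $+1$, and we prove nothing about Tate--Shafarevich groups.

\subsection{Signed local conditions and anticyclotomic heights}
Let $V=V_pE$. For a finite extension $L$ of $K_p$, let $L_n$ be the layers of $L_\infty:=LK_\infty$. Let $\gamma$ generate $\Gamma:=\Gal(L_\infty/L)$, and put
$$S:=\gamma-1,\qquad \Lambda:=\Z_p[[S]],\qquad \HH:=\varprojlim H^1(L_n,T_pE).$$
A character $\chi$ of $\Gamma$ gives a specialisation map $\HH\to H^1(L,V\otimes\chi^{-1})$.

Let $\RR$ be the bounded Robba ring. It consists of the Laurent series in $S$ over $\Q_p$ which converge and are bounded on some annulus $0<v(S)\le t$. It is a field, so each nonzero element is defined and nonzero at almost all finite-order $\chi$.

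\begin{thm}\label{B}
There is a finite extension $L^0/K_p$ with the following property. Let $L'/L^0$ be finite, let $L$ be a sufficiently high layer of $L'K_\infty/L'$, and put $d=[L:\Q_p]$. For each sign $\pm$ there are classes
$$Z_1^\pm,\dots,Z_d^\pm\in\HH\otimes_\Lambda\RR$$
which specialise to a basis of $H^1_f(L,V\otimes\chi^{-1})$ for almost all $\chi$ of order $p^n$ with $(-1)^n=\pm1$.
\end{thm}

We also compute the first derivatives of these classes, in Proposition \ref{jet}. This has the following consequence for the anticyclotomic height pairing $h$, defined in \eqref{height}.

\begin{thm}\label{C}
Let $F\supset B$ be a number field. For all large $n$, we have $h(P,Q)=0$ whenever $P,Q\in E(FK_n)$ have trace zero to $FK_{n-1}$.
\end{thm}

\subsection{An application to ranks}
Let $F\supset B$ be a finite Galois extension of $\Q$. Let $s(F)$ be the sum of the dimensions of the conjugate-orthogonal irreducible representations of $\Gal(F/B)$.

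\begin{cor}\label{D}
Assume \eqref{inert}. Then ${\rm rank}_\Z\,E(FK_n)\le 2s(F)p^n+O(1)$. If $F_0/\Q$ is any Galois extension of odd degree, then $E(F_0K_\infty)/E(K_\infty)$ has finite rank.
\end{cor}

\subsection{Earlier work and outline of the proof}
When $K=K'$ and $\rho$ is trivial, the growth of the rank is known from the work of Greenberg, Rohrlich, Gross--Zagier and Rubin; see \cite{Gr,Ro,Ru,AH}. In that case the bound $1$ is attained for infinitely many $\chi$. For ring class characters of a field other than the CM field, the basic non-vanishing results are those of Cornut and Vatsal \cite{Co,Va}. See \cite{KL} for recent work on Mazur's conjecture over $K$ itself.

Signed local conditions go back to Rubin \cite{Ru} and Kobayashi \cite{Ko1}; see also \cite{IP}. Over $K_p$ they are defined over $\Lambda$, and their structure was determined by Burungale--Kobayashi--Ota \cite{BKO}, with recent extensions to ramified primes and to $p=2$ in \cite{BKNO,BK}. The idea of producing local points from Gross's quasi-canonical liftings comes from \cite{BKO}. The main new point of Theorem \ref{B} is that the base field is arbitrary, at the price of replacing $\Lambda$ by $\RR$.

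To prove it, we show that the quasi-canonical liftings define an overconvergent Witt vector. Such vectors lift to finite extensions, as in the cyclotomic theory of Cherbonnier--Colmez \cite{CC}. A truncated form of Kobayashi's series then gives points at level $m$ after multiplication by $S^{Cm}$, and this loss is small enough for a limit to exist near the boundary of the disc.

The passage to Theorem \ref{C} follows the principle that universal norms have height zero \cite{MT,Ne}; see \cite{Ko2} for a supersingular version. The transcendence step adapts the argument of Bertrand \cite{Be} on the non-vanishing of $p$-adic heights of CM elliptic curves.

\section{Proofs}

We fix an embedding $\Qb\subset\Qb_p$, normalise the valuation by $v(p)=1$, and use the branch $\log p=0$. After an isogeny over $\Q$ we may assume that ${\rm End}(E_{\Qb})=\OO_{K'}$. We write $\kappa$ for Kummer maps, and $\delta$ for a square root of the discriminant of $K$.

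\subsection{Logarithms on the Poincar\'e biextension}
Let $G/\Qb_p$ be an extension of an abelian variety with good reduction by a torus. There is a unique homomorphism $\log\colon G(\Qb_p)\to\Lie G$ which is the usual logarithm on integral points and our chosen branch on the torus. It is functorial in $G$.

Let $\PP$ be the Poincar\'e biextension of $E\times E$ by $\Gm$. Its restrictions $G_Q:=\PP|_{E\times Q}$ and $G'_P:=\PP|_{P\times E}$ are extensions of $E$ by $\Gm$. The dual of $[\vartheta]$ is $-[\vartheta]$, so $\PP_{[\vartheta]P,Q}=\PP_{P,-[\vartheta]Q}$. For $s\in\PP_{P,Q}(\Qb_p)$ and $s'\in\PP_{[\vartheta]P,Q}(\Qb_p)$, put
\begin{align*}
a(s,s')&:=\log_{G_Q}s-\vartheta^{-1}\log_{G_Q}s',\\
b(s,s')&:=\log_{G'_P}s+\vartheta^{-1}\log_{G'_P}s'.
\end{align*}
Both vectors project to $0$ in $\Lie E$, so they belong to $\Lie\Gm=\Qb_p$.

\begin{lm}\label{lambda}
The number $\lambda(s):=\frac12(a(s,s')+b(s,s'))$ is independent of $s'$. The function $\lambda$ is additive for both partial group laws, commutes with $G_{\Q_p}$, and satisfies $\lambda(us)=\lambda(s)+\log u$.
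\end{lm}

\begin{proof}
Multiplying $s'$ by $u$ changes $a$ and $b$ by opposite amounts. Multiplying $s$ by $u$ adds $\log u$ to both. The function $a$ is additive in $P$ because $\log_{G_Q}$ is a homomorphism. It is additive in $Q$ by functoriality for $G_Q\times_EG_{Q'}\to G_{Q+Q'}$. The same applies to $b$. Finally, replacing $\vartheta$ by $-\vartheta$ and $s'$ by its inverse changes neither $a$ nor $b$, which gives the Galois equivariance.
\end{proof}

Up to a scalar, the $\Q_p$-valued id\`ele class character attached to $K_\infty/K$ has $p$-component $\Tr_{K_p/\Q_p}(\delta\log(\cdot))$. We normalise it in this way. For a number field $F\supset B$, let $(\ell_v)_v$ be its composite with the norm from $F$. For $P,Q\in E(F)$, choose $s\in\PP_{P,Q}(F)$ and define
\begin{equation}\label{height}
h(P,Q):=\sum_{v\mid p}\Tr_{F_v/\Q_p}(\delta\lambda(s))+\sum_{v\nmid p\infty}\ord_v(s)\,\ell_v(\varpi_v).
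\end{equation}
Here $\ord_v(s)\in\Q$ is computed on a good model over an extension of $F_v$, with $\ord_v(\varpi_v)=1$. By reciprocity, $h$ is independent of $s$. It is bilinear by Lemma \ref{lambda}.

\subsection{A linear independence result}
Let $\LL\subset\Qb_p$ be the $\Qb$-span of $\log\Qb^\times$. If $s$ and $s'$ are algebraic, the class of $a(s,s')$ modulo $\LL$ depends only on $P$ and $Q$. We obtain a $\Qb$-bilinear map
$$a\colon M\times M\to\Qb_p/\LL.$$
By the symmetry of $\PP$, the class of $b(s,s')$ is $a(Q,P)$.

Using the point $s^{\vartheta^2}$ above $[\vartheta]^2P$ gives $a([\vartheta]P,Q)=-\vartheta\,a(P,Q)$. Since $G_{[\vartheta]Q}$ is the pullback of $G_Q$ by $-[\vartheta]$, we also have $a(P,[\vartheta]Q)=\vartheta\,a(P,Q)$. Hence $a$ factors through $M^-\otimes M^+$.

For $v\nmid p$, reciprocity shows that $\ell_v(\varpi_v)\in\LL$. So if $F/\Q$ is Galois and $\sgn$ is the quadratic character of $K$, then
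\begin{equation}\label{hmod}
2h(P,Q)\equiv\delta\sum_{\sigma\in\Gal(F/\Q)}\sgn(\sigma)\bigl(a(\sigma P,\sigma Q)+a(\sigma Q,\sigma P)\bigr)\pmod\LL .
\end{equation}

We use the following case of the $p$-adic analytic subgroup theorem \cite{FP}. \emph{Let $G/\Qb$ be a semi-abelian variety and $W\subset\Lie G$ a $\Qb$-subspace. Let $g\in G(\Qb)$ lie in a compact subgroup of $G(\Qb_p)$, with $0\ne\log g\in W\otimes\Qb_p$. Then a nonzero multiple of $g$ lies in an algebraic subgroup $G'$ with $\Lie G'\subset W$.}

\begin{prop}\label{trans}
The map $a\colon M^-\otimes M^+\to\Qb_p/\LL$ is injective.
\end{prop}

\begin{proof}
Let $P_1,\dots,P_r\in E(\Qb)$ be independent over $\OO_{K'}$, and suppose that $\sum c_{ij}a(P_i,P_j)=0$ with $c_{ij}\in\Qb$. We must show that all $c_{ij}$ vanish.

Let $G$ be the fibre product over $E$ of the groups $G_{P_j}$ and $[\vartheta]^*G_{P_j}$. It is an extension of $E$ by $\Gm^{2r}$, classified by the points $P_j$ and $-[\vartheta]P_j$. These points are independent over $\Z$, so $G$ has no nontrivial characters.

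The formula for $a$ defines linear forms $a_j$ on $\Lie G$ over $\Qb$, whose restrictions to $\Lie\Gm^{2r}$ are linearly independent. If $g_i\in G(\Qb)$ lifts $P_i$, our relation reads
$$\sum_{i,j}c_{ij}\,a_j(\log g_i)+\sum_{k=1}^tc_k\log\alpha_k=0$$
for some $c_k\in\Qb$ and $\alpha_k\in\Qb^\times$. Multiplying torus coordinates by rational powers of $p$ does not change logarithms. So we may assume that $g=((g_i),(\alpha_k))\in\mathbf G:=G^r\times\Gm^t$ is integral at $p$.

The subgroup theorem gives $G'\subset\mathbf G$ containing a multiple of $g$, on whose Lie algebra the displayed linear form vanishes. By the independence of the $P_i$, the group $G'$ maps onto $E^r$, so $\mathbf G/G'$ is a torus. The form is therefore a combination of differentials of characters of $\mathbf G$. All such characters are trivial on $G^r$, whence $c_{ij}=0$.
\end{proof}

\subsection{Quasi-canonical liftings}
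Let $\FF$ be the formal group over $\Z_p$ with logarithm
$$\log_\FF X=\sum_{k\ge0}(-p)^{-k}X^{p^{2k}}.$$
Over $\OO:=\OO_{K_p}$ it is the Lubin--Tate group for the uniformiser $-p$. Fix cyclic subgroups $C_1\subset C_2\subset\cdots$ of $\FF$, with $C_n$ of order $p^n$, and let $H_n/K_p$ be the field of definition of $C_n$. The union $H_\infty$ is totally ramified over $K_p$, with Galois group $\OO^\times/\Z_p^\times$. It is a finite extension of $K_pK_\infty$.

Some twist of $E$ over $\Q$ has good reduction at $p$ with $a_p=0$, and by \cite{Ho} its formal group is isomorphic to $\FF$. We can therefore choose $L^0/K_p$ finite such that $E$ has good reduction over $L^0$, with formal group $\FF$, and $L^0K_\infty=L^0H_\infty$.

Let $X$ be a parameter on the universal deformation space of $\FF_{\mathbf F_p}$ over $\Z_p$, vanishing at $\FF$. The quotient $\FF/C_n$, rigidified by the $n$-th power of Frobenius, has a parameter $x_n$. We need four standard facts.

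\begin{enumerate}
\item[(Q1)] The element $x_n$ is a uniformiser of $H_n$ \cite[Proposition 5.3]{Gro}.

\item[(Q2)] For some $b_0\ge1$ there is a series
$$\Pi\in X^p\bigl(1+(p/X^{b_0})\,\Z_p[[X,p/X^{b_0}]]\bigr)$$
with $\Pi(x_n)=x_{n-1}$ for large $n$. It describes the quotient by the canonical subgroup, which is an overconvergent lift of Frobenius \cite[Chapter 3]{Ka1}. The canonical quotient of $\FF/C_n$ is $\FF/(C_n+\FF[p])$, and $[-p]$ identifies this with $\FF/C_{n-1}$.

\item[(Q3)] For $g\in\Gal(H_\infty/K_p)$ there is $A_g\in\OO[[X]]$ with $g(x_n)=A_g(x_n)$ for all even $n$, and $A_g\to X$ in the $(p,X)$-adic topology as $g\to1$. Indeed, $g$ moves the $C_n$ by an element of $\OO^\times={\rm Aut}(\FF)$, which acts on the deformation space.

\item[(Q4)] There are $\tau_i\in\Z_p[[X]]$ with $\Tr_{H_n/H_{n-1}}x_n^i=\tau_i(x_{n-1})-x_{n-2}^i$ for $n\ge3$. One takes for $\tau_i$ the image of $X^i$ under the Hecke correspondence of degree $p+1$. The quotients of $\FF/C_{n-1}$ by its subgroups of order $p$ are $\FF/C_{n-2}$ and the $p$ conjugates of $\FF/C_n$.
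\end{enumerate}

\subsection{Witt vectors with trace-zero components}
Let $\mathbf C_p^\flat$ be the tilt of $\mathbf C_p$. For $x\in\mathbf C_p^\flat$ and $n\in\Z$, put $x^{(n)}:=(x^{1/p^n})^\sharp\in\mathbf C_p$. For $f=\sum_{i\ge0}p^i[f_i]\in W(\mathbf C_p^\flat)$ and $r>0$, put
$$w_r(f):=\inf_i\,(i+r\,v(f_i)),\qquad \theta_n(f):=\sum_ip^if_i^{(n)}.$$
The function $w_r$ is ultrametric and satisfies $w_r(fg)\ge w_r(f)+w_r(g)$. The vectors with $w_r(f)>-\infty$ for some $r$ form a ring $W^\dagger$, stable under Galois and under the Frobenius $\varphi$.

On $\{w_r>-\infty\}$, the map $\theta_n$ is a Galois-equivariant ring homomorphism as soon as $p^{-n}<r$, and $\theta_n\varphi=\theta_{n-1}$. For $f\in W^\dagger$ we have $w_r(f-[f_0])>1/2$ for small $r$. Consequently, if $f_0\ne0$, then $f$ is a unit of $W^\dagger$ and $v(\theta_nf)=p^{-n}v(f_0)$ for large $n$. In particular, an element of $W^\dagger$ is determined by infinitely many of the $\theta_n(f)$.

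\begin{lm}\label{u}
There is $u\in W^\dagger$ with $\theta_n(u)=x_n$ for large $n$. It satisfies $g(u)=A_g(u)$ for all $g\in G_{K_p}$.
\end{lm}

\begin{proof}
By (Q2), $v(x_n^p-x_{n-1})\ge1/2$ for large $n$. So there is $\bar u\in\mathbf C_p^\flat$ with $v(\bar u^{(n)}-x_n)\ge1/2$ for large $n$.

The map $\varphi^{-1}\circ\Pi$ preserves the $p$-adically closed set
$$\Bigl\{[\bar u]\Bigl(1+\sum_{i\ge1}p^i[e_i]\Bigr):v(e_i)\ge-ib_0v(\bar u)\Bigr\}\subset W^\dagger .$$
It is a $p$-adic contraction there, since $\Pi\equiv X^p\bmod p$. Let $u$ be its fixed point, so that $\Pi(\theta_nu)=\theta_{n-1}u$ for large $n$.

Put $\epsilon_n:=v(\theta_nu-x_n)$. For large $n$ we have $\epsilon_n\ge1/2$, and the shape of $\Pi$ gives
$$\epsilon_{n-1}\ge\min(p\epsilon_n,\ \epsilon_n+1-o(1))\ge\epsilon_n+1/2.$$
Hence $\epsilon_n=\infty$ for large $n$. The last assertion follows from (Q3).
\end{proof}

\begin{prop}\label{N}
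Let $L'/L^0$ be finite, and let $L$ be a sufficiently high layer of $L'K_\infty/L'$. There are an integer $C\ge1$ and a subset $\NN\subset W(\widehat L_\infty^\flat)$ such that:
\begin{enumerate}
\item[(i)] $w_1(S^kf)\ge2k/C$ for all $f\in\NN$ and $k\ge0$;
\item[(ii)] for every $n\ge1$, the set $\theta_n(\NN)$ lies in $L_n$, and its $\Q_p$-span is the kernel of $\Tr_{L_n/L_{n-1}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Passing to a layer, we may assume that $L_\infty/L'$ is totally ramified, with residue field $\mathbf F$. By (Q1), the tilt of $\widehat H_\infty$ is the completed perfection of $\mathbf F_{p^2}((\bar u))$. By \cite[Theorem 3.7]{Sc}, the finite extension $L_\infty/H_\infty$ corresponds to a separable extension $\mathbf F((\bar z))$ of $\mathbf F_{p^2}((\bar u))$ of the same degree.

Write $\bar u=\bar R(\bar z)$, and lift $\bar R$ to $R\in X\,W(\mathbf F)[[X]]$. The derivative $\bar R'$ has finite order $t$. For small $r$ we have $w_r(R([\bar z])-u)>2w_r(R'([\bar z]))$. Newton's method therefore gives a lift $z\in W^\dagger\cap W(\widehat L_\infty^\flat)$ of $\bar z$ with $R(z)=u$. Consider the ring and ideal
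$$\BB:=W(\mathbf F)[[z,\,p/z^{2t+2}]]\subset W^\dagger,\qquad J:=(z,\,p/z^{2t+2}).$$
In $\BB$, the element $R'(z)$ is $z^t$ times a unit.

Let $g\in\Gal(L_\infty/L')$ be close to $1$. By Lemma \ref{u} and (Q3), $g(u)-u\in z^{2t+2}\BB$. So $R(z')=g(u)$ has a solution $z'\in z+z^{t+2}\BB$. By continuity $g(\bar z)\equiv\bar z\bmod\bar z^{t+1}$. Uniqueness in Hensel's lemma, applied first modulo $p$ and then $p$-adically, gives $g(z)=z'$. Thus
\begin{equation}\label{gz}
g(z)\in z+z^{t+2}\BB,\qquad\text{and so}\qquad(g-1)J^k\subset J^{k+1}\quad(k\ge0).
\end{equation}

Let $n$ be large, and let $g$ fix $L'H_n$. Then $\theta_n(z)$ and $g\theta_n(z)$ both solve $R^{\varphi^{-n}}(X)=x_n$, and they are congruent modulo $\theta_n(z)^{t+2}$. By Hensel's lemma they are equal, so $\theta_n(z)\in L'H_n$. Its valuation is $v(x_n)/\ord\bar R$, while $[L'H_n:H_n]=[\mathbf F:\mathbf F_{p^2}]\ord\bar R$. Hence $\theta_n(z)$ generates $L'H_n$ over $W(\mathbf F)[1/p]$.

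Let $\NN_0$ consist of the elements
$$\alpha\,\varphi(z)^j\bigl(pu^i-\tau_i(\varphi u)+(\varphi^2u)^i\bigr),\qquad\alpha\in W(\mathbf F),\quad j\ge0,\quad 0<i<p.$$
By (Q4), $\theta_n$ sends such an element to
$$\varphi^{-n}(\alpha)\,\theta_{n-1}(z)^j\,(px_n^i-\Tr_{H_n/H_{n-1}}x_n^i).$$
For large $n$, these values span the kernel of the trace from $L'H_n$ to $L'H_{n-1}$.

Finally, take $n_0$ large, and put $L=L'H_{n_0}$ and $\NN=\varphi^{-n_0}\NN_0$. Then (ii) holds. Each $f\in\NN$ is a sum of products of elements of the rings $\varphi^{j-n_0}\BB$, $j=0,1,2$. On the ideals $\varphi^{j-n_0}J$, the function $w_1$ has a positive lower bound. So (i) follows from \eqref{gz} and the identity
$$S^k(xy)=\sum_j\binom kjS^j(x)\,\gamma^jS^{k-j}(y).\qedhere$$
\end{proof}

\subsection{Construction of the signed classes}\label{signed}
Keep $L$, $C$, $\NN$ as in Proposition \ref{N}. The group $E(L_\infty)[p^\infty]$ is finite, because $G_{L_\infty}$ acts on $T_pE$ through an open subgroup of $\Z_p^\times$. By local duality, this has the following standard consequences:
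\begin{itemize}
\item $\HH$ is torsion-free, and $\HH[1/p]$ is free of rank $2d$ over $\Lambda[1/p]$;
\item the fibre of $\HH[1/p]$ at a finite-order $\chi$ is $H^1(L,V\otimes\chi^{-1})$;
\item the cokernels of $\HH\to H^1(L_m,T_pE)$ have bounded exponent.
\end{itemize}
We fix a basis of $\HH[1/p]$ for which $\HH\subset\Lambda^{2d}$.

Put $\eta(X):=\log_\FF(X^p)$. The series $\eta(X+_\FF Y)-\eta(X)-\eta(Y)$ has integral coefficients, since $X^p$ is an endomorphism of $\FF$ modulo $p$. For a Witt vector $f$ with $w_1(f)\ge0$, put
$$\mathfrak l_m(f):=\sum_{0\le2k<m}(-p)^{-k}\,\theta_{m-2k}(f).$$

\begin{lm}\label{points}
There is an integer $e\ne0$ with the following property. For $f\in\NN$ and $m\ge2$, there is $P_m\in\FF(L_m)$ such that $\kappa(P_m)$ lifts to a class $y_m\in\HH$, and
$$\log_\FF P_m=e\,\mathfrak l_m(S^{Cm}f),\qquad \eta(P_m)\equiv e\,\mathfrak l_{m-1}(S^{Cm}f)\pmod{\OO_{\mathbf C_p}}.$$
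\end{lm}

\begin{proof}
Write $S^{Cm}f=\sum p^i[g_i]$, so that $i+v(g_i)\ge2m$. We claim that for $m'\in\{m-1,m\}$,
\begin{equation}\label{trunc}
\mathfrak l_{m'}(S^{Cm}f)\equiv\sum_{i\le m}p^i\log_\FF g_i^{(m')}\pmod{\OO_{\mathbf C_p}}.
\end{equation}
Both sides are sums of terms $(-p)^{-k}p^ig_i^{(j)}$ with $j=m'-2k$.

The terms occurring only on the left have $i>m$ and $j\ge1$. Their valuation is at least
$$-m/2+(1-p^{-j})i+2mp^{-j}\ge0.$$
The terms occurring only on the right have $i\le m$ and $j\le0$. Since then $v(g_i)\ge m$, their valuation is at least $-(m+|j|)/2+mp^{|j|}\ge0$. This proves \eqref{trunc}.

Consider the point $\sum_{i\le m}[p^{i+2}]\,g_i^{(m)}$ of $\FF(\widehat L_\infty)$. By \eqref{trunc}, we can add to it a point with parameter divisible by $p^2$, so as to obtain a point $P$ with $\log_\FF P=p^2\mathfrak l_m(S^{Cm}f)$. Now $\eta$ is additive modulo $\OO_{\mathbf C_p}$, and $\eta(g_i^{(m)})=\log_\FF g_i^{(m-1)}$. So we also get $\eta(P)\equiv p^2\mathfrak l_{m-1}(S^{Cm}f)$.

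As $\log_\FF P\in L_m$, the conjugates of $P$ over $L_m$ differ from it by elements of $E(L_\infty)[p^\infty]$. A fixed multiple of $P$ is therefore defined over $L_m$, and the Kummer class of a further fixed multiple lifts to $\HH$.
\end{proof}

Let $\chi$ be a character of $\Gamma$ of order $p^n>1$. The logarithm identifies $H^1_f(L,V\otimes\chi^{-1})$ with the $\chi$-eigenspace of $L_n\otimes_{\Q_p}\Qb_p$, which has dimension $d$. By Proposition \ref{N}(ii), it is spanned by the elements
$$r_\chi(f):=\sum_{g\in\Gal(L_n/L)}g\theta_n(f)\otimes\chi(g)^{-1},\qquad f\in\NN.$$

Fix $f\in\NN$ and a parity, and let $m$ run through the integers of that parity. With $\Phi_{p^j}$ denoting the cyclotomic polynomials, put
$$\Omega_m:=\prod_{1\le j<m,\ j\not\equiv m\,(2)}\Phi_{p^j}(1+S).$$

Let $1\le n\le m$. By the trace condition, only a term of $\mathfrak l_m$ involving $\theta_n$ can contribute to $y_m(\chi)$. Hence $y_m(\chi)=0$ if $n\not\equiv m\bmod2$, and otherwise
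$$y_m(\chi)=e\,(-p)^{(m-n)/2}(\chi(\gamma)-1)^{Cm}\,r_\chi(f).$$
In particular $\Omega_m$ divides $y_m$ in $\Lambda^{2d}$. Define
$$Y_m:=(-1)^{\lfloor m/2\rfloor}\,\frac{y_m}{S^{Cm}\,\Omega_m}\in S^{-Cm}\Lambda^{2d}.$$
For $n\equiv m\bmod2$ we have $\Omega_m(\chi)=p^{(m-n)/2}\Omega_n(\chi)$. Therefore
\begin{equation}\label{value}
Y_m(\chi)=(-1)^{\lfloor n/2\rfloor}\,e\,\Omega_n(\chi)^{-1}\,r_\chi(f),
\end{equation}
which does not depend on $m\ge n$.

\begin{lm}\label{conv}
The sequence $Y_m$ converges locally uniformly on the annulus $0<v(S)\le1/(8C)$ to a bounded analytic function. Its limit is thus an element $Z(f)\in\HH\otimes\RR$.
\end{lm}

\begin{proof}
By \eqref{value}, $Y_{m+2}-Y_m$ lies in $S^{-C(m+2)}\Omega_{m+1}\Lambda^{2d}$. At a point of the annulus with $v(S)=t$, we have
$$v(\Phi_{p^j}(1+S))\ge\min(1,p^{j-1}t)\ge8Ct\qquad\text{whenever }p^{j-1}\ge8C.$$
It follows that $v(Y_{m+2}-Y_m)\ge t\,(3Cm-O(1))$, with a constant independent of $t$ and $m$. This gives both convergence and boundedness.
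\end{proof}

\subsection{The signed classes to first order}\label{first}
Let $\ell\colon\Gal(K_\infty/K)\to\Q_p$ correspond to our id\`ele class character; its sign is fixed below. For a Galois representation $U$, let $\widetilde U$ be $U\otimes\Q_p[\varepsilon]/(\varepsilon^2)$, twisted by $1-\varepsilon\ell$.

Let $k\supset B$ be a number field or a finite completion of one, and let $Q\in E(k)$. There is an exact sequence
$$0\to\varepsilon\Q_p(1)\to\widetilde{V_pG_Q}\to\widetilde V\times_VV_pG_Q\to0 .$$
Since $H^0(k,V)=0$, a class in $H^1$ of the last term is a pair $(\tilde x,\xi)$ in $H^1(k,\widetilde V)\times H^1(k,V_pG_Q)$ whose members have the same image in $H^1(k,V)$. Denote its boundary by
$$o(\tilde x,\xi)\in H^2(k,\Q_p(1)).$$
For a completion $k$ at a place $v$, we identify this group with $\Q_p$. We choose the sign of $\ell$ so that $o(0,\kappa(u))=\ell_v(u)$ for $u\in k^\times$.

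Now let $k=L_n$. Call $Q\in E(k)$ \emph{small} if it lies in $\FF(p^2\OO_k)$. Choose a section $s(X,X')$ of $\PP$ over $\FF\times\FF$, defined over $\OO_L$, which extends the canonical trivialisations along both axes.

\begin{lm}\label{quasi}
For small $Q$, the function $\lambda$ is continuous on $G_Q(k)$. There is $q(Q)\in k$, additive and $\Gal(k/L)$-equivariant in $Q$, such that
$$P\longmapsto\lambda(s(P,Q))-q(Q)\,\eta(P)$$
is bounded on $\FF(\Qb_p)$.
\end{lm}

\begin{proof}
Take $s'=s([\vartheta]X,X')$. Then $a$ and $b$ become power series in $L[[X,X']]$. The derivatives $\partial_Xa$ and $\partial_{X'}b$ are pullbacks of integral invariant differentials, so they have integral coefficients. Moreover $a(0,X')=b(X,0)=0$. This proves continuity, and shows that $b(X,Q)$ has bounded coefficients.

The series $a_Q(X):=a(X,Q)$ has bounded derivative. Consider the three differences
\begin{gather*}
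a_Q(X+_\FF Y)-a_Q(X)-a_Q(Y),\\
a_Q([\vartheta]X)+\vartheta\,a_Q(X),\qquad a_{Q+Q'}-a_Q-a_{Q'}.
\end{gather*}
Each is a linear combination of logarithms of the units which measure the non-additivity of $s$. These units are $\equiv1\bmod p^2$, as $Q$ and $Q'$ are small. So the three differences have bounded coefficients.

The first bound says that $a_Q$ is a quasi-logarithm of $\FF$. Modulo bounded series, the quasi-logarithms form a $k$-vector space of dimension $2$ \cite[\S5.3]{Ka2}. On it, $[\vartheta]$ has the eigenvector $\log_\FF$ with eigenvalue $\vartheta$. It also has the eigenvector $\eta$ with eigenvalue $-\vartheta$, because $([\vartheta]X)^p\equiv[-\vartheta](X^p)\bmod p$.

By the second bound, $a_Q$ is congruent to $2q(Q)\eta$ for a unique $q(Q)\in k$. Additivity follows from the third bound, and equivariance from uniqueness.
\end{proof}

Let $Q$ be small. By continuity, $\Tr_{k/\Q_p}(\delta\lambda(\cdot))$ defines a linear form on the $\Q_p$-span of $\kappa(G_Q(k))$. Let $\tilde x\in H^1(k,\widetilde V)$ have image in $H^1_f(k,V)$. Choose $\xi$ in that span with the same image, and put
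\begin{equation}\label{beta}
\beta(\tilde x,Q):=o(\tilde x,\xi)-\Tr_{k/\Q_p}(\delta\lambda(\xi)).
\end{equation}
This is independent of $\xi$, by Lemma \ref{lambda} and the normalisation of $\ell$. It is linear in $\tilde x$ and invariant under $\Gal(k/L)$. It vanishes for $\tilde x\in\varepsilon H^1_f(k,V)$, because $(\varepsilon\kappa(P),0)$ lifts to $\varepsilon\kappa(s)$ for any $s\in G_Q(k)$ above $P$. We extend it $\Qb_p$-linearly in $\tilde x$.

For $\chi$ of order $p^n$, put $\tilde\chi:=\chi\cdot(1+\varepsilon\ell)$. An element $Z\in\HH\otimes\RR$ which is defined at $\chi$ can be specialised at $\tilde\chi$. By restriction, we view $Z(\tilde\chi)$ in $H^1(k,\widetilde V)\otimes\Qb_p$.

\begin{prop}\label{jet}
Let $\chi$ have order $p^n>1$, with $n$ of the chosen parity and $v(\chi(\gamma)-1)\le1/(8C)$. Let $Q\in E(L_n)$ be small, with trace zero to $L_{n-1}$. Then $\beta(Z(f)(\tilde\chi),Q)=0$ for all $f\in\NN$.
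\end{prop}

\begin{proof}
The implied constants below are independent of $m$. Let $\tilde x_m\in H^1(k,\widetilde V)$ be the image of $y_m$. We first show that
\begin{equation}\label{est}
v(\beta(\tilde x_m,Q))\ge m-O(1).
\end{equation}
Put $s_m:=s(P_m,Q)\in G_Q(L_m)$. In \eqref{beta}, take for $\xi$ the Kummer class of the norm of $s_m$ to $k$. We bound the two terms separately.

Rescale $\ell$ to a surjection $\ell'\colon G_k\to\Z_p$. The character $1-\varepsilon\ell'$ is trivial modulo $p^{m-n}$ on $G_{L_m}$. Corestriction of $\kappa(s_m)$ therefore gives a class over $k$ with coefficients in $T_pG_Q\otimes(\Z/p^{m-n})[\varepsilon]$, twisted by this character. Modulo $p^{m-n}$ it lifts both $\tilde x_m$ and $\xi$. It thus lifts the pair, up to an error killed by the order of $E(k)[p^\infty]$. Hence $v(o(\tilde x_m,\xi))\ge m-O(1)$.

The second term is $\Tr_{L_m/\Q_p}(\delta\lambda(s_m))$. By Lemmas \ref{points} and \ref{quasi},
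$$\lambda(s_m)=e\,q(Q)\,\mathfrak l_{m-1}(S^{Cm}f)+\mu_m,$$
with $\mu_m\in L_m$ bounded. Since $L_\infty/L$ is a ramified $\Z_p$-extension, $v(\Tr_{L_m/k}\mu_m)\ge m-O(1)$ by \cite[\S3.1]{Ta}.

The sum $\mathfrak l_{m-1}$ involves only the $\theta_j$ with $j\not\equiv n\bmod2$. Those with $j>n$ have trace zero to $k$, and those with $j<n$ lie in $L_{n-1}$. So $\Tr_{L_m/k}\mathfrak l_{m-1}(S^{Cm}f)$ lies in $L_{n-1}$. As $q(Q)$ has trace zero to $L_{n-1}$, the main term contributes nothing. This proves \eqref{est}.

We have $y_m(\tilde\chi)=\sum_{g\in\Gal(k/L)}\chi(g)^{-1}g\tilde x_m$. Applying \eqref{est} to the conjugates of $Q$ gives the same bound for $\beta(y_m(\tilde\chi),Q)$. Since $\beta$ kills $\varepsilon H^1_f$,
$$\beta(Y_m(\tilde\chi),Q)=\pm\frac{\beta(y_m(\tilde\chi),Q)}{(\chi(\gamma)-1)^{Cm}\,\Omega_m(\chi)}.$$
The denominator has valuation at most $m/8+m/2+O(1)$, so the left side tends to $0$. By Lemma \ref{conv}, $Y_m(\tilde\chi)$ tends to $Z(f)(\tilde\chi)$, and the proposition follows.
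\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{B}]
Fix a parity, and a character $\chi_0$ of that parity in the annulus of Lemma \ref{conv}. Choose $f_1,\dots,f_d\in\NN$ such that the $r_{\chi_0}(f_i)$ are independent, and put $Z_i^\pm:=Z(f_i)$.

By \eqref{value}, some $d\times d$ minor of these vectors is nonzero at $\chi_0$. It is therefore nonzero at almost all $\chi$. Again by \eqref{value}, the values at characters of the given parity lie in $H^1_f$, which has dimension $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may enlarge $F$, since this only rescales $h$. First make it Galois over $\Q$, with completions above $p$ containing $L^0$. Then replace it by a high layer of $FK_\infty$. Now the places $v\mid p$ are totally ramified in $F_\infty:=FK_\infty$, and the preceding results apply to each $L=F_v$, with $\Gamma=\Gal(F_\infty/F)$. Write $F_n$ for the layers, and fix a parity.

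Let $\Sigma$ be the set of places of $F$ which are bad for $E$ or divide $p\infty$. Let $\HH_F$ be the first Iwasawa cohomology group of $T_pE$ along $F_\infty$, with ramification restricted to $\Sigma$. It is finitely generated over $\Lambda$, and so is the second cohomology group. Hence the specialisations of $\HH_F$ span $H^1(G_{F,\Sigma},V\otimes\chi^{-1})$ for almost all $\chi$.

Choose generators of $\HH_F$. Localisation gives a map of finite-dimensional vector spaces over the field $\RR$,
$$\RR^t\longrightarrow\bigoplus_{v\mid p}(\HH_v\otimes\RR)\big/\langle Z_{v,1},\dots,Z_{v,d_v}\rangle,$$
where the $Z_{v,i}$ are the classes just constructed. For almost all $\chi$, its matrix is defined at $\chi$ and has its generic rank there. So the kernel at $\chi$ is spanned by specialisations of the generic kernel.

Let $\chi$ have large order $p^n$, of the given parity. Let $P=\sum c_jP_j$ lie in the $\chi$-eigenspace of $E(F_n)\otimes\Qb_p$. By Theorem \ref{B}, its Kummer class comes from the kernel at $\chi$. Specialising the generic kernel at $\tilde\chi$, we obtain a global lift
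$$\tilde x\in H^1(G_{F_n,\Sigma},\widetilde V)\otimes\Qb_p$$
of $\kappa(P)$. For $v\mid p$, its localisation $\tilde x_v$ is a $\Qb_p[\varepsilon]$-combination of the $Z_{v,i}(\tilde\chi)$.

Let $Q\in E(F_n)$ have trace zero to $F_{n-1}$. Replacing $Q$ by a multiple, we may assume that it is small at every $v\mid p$. Choose $s_j\in G_Q(F_n)$ above $P_j$, and put $\xi=\sum c_j\kappa(s_j)$. We compute the local invariants of $o(\tilde x,\xi)$.

For $v\mid p$, Proposition \ref{jet} gives $\beta(\tilde x_v,Q)=0$. The invariant is therefore $\sum_jc_j\Tr_{F_{n,v}/\Q_p}(\delta\lambda(s_j))$.

For finite $v\nmid p$, we have $H^1(F_{n,v},V)=0$. So $\tilde x_v=0$ and $\kappa(s_j)=\ord_v(s_j)\kappa(\varpi_v)$. The invariant is $\sum_jc_j\ord_v(s_j)\ell_v(\varpi_v)$.

The invariants add up to zero, which says that $h(P,Q)=0$. The eigenspaces for the characters of order $p^n$ span the trace-zero part of $E(F_n)\otimes\Qb_p$. Treating both parities completes the proof.
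\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose $F\supset B$ Galois over $\Q$ such that $\rho$ is trivial on $G_F$. Let $\chi$ have large order $p^n$, and suppose that $m(\rho\otimes\chi)\ne0$.

Complex conjugation on the coefficients $\Qb$ commutes with $G_\Q$ and exchanges $M^+$ and $M^-$. So there is a nonzero $G_B$-map $j\colon(\rho\otimes\chi)^\vee\to M^-$. Fix it, and let $i\colon\rho\otimes\chi\to M^+$ be any nonzero $G_B$-map. Both maps are injective.

Let $P$ lie in the image of $i$, and $Q$ in the image of $j$. Both have trace zero from $FK_n$ to $FK_{n-1}$, so $h(P,Q)=0$ by Theorem \ref{C}. We have $\sgn(c)=-1$, and $c$ exchanges $M^+$ and $M^-$. Formula \eqref{hmod} and Proposition \ref{trans} therefore give
$$\sum_{\sigma\in\Gal(FK_n/K')}\sgn(\sigma)\,(\sigma Q\otimes\sigma P-c\sigma P\otimes c\sigma Q)=0\qquad\text{in }M^-\otimes M^+ .$$
The group $G_F$ acts on the second factors $\sigma P$ and $c\sigma Q$ through $\chi^{\sgn(\sigma)}$. As $\chi^2$ is nontrivial on $G_F$, the terms with $\sgn(\sigma)=1$ cancel among themselves:
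\begin{equation}\label{tensor}
\sum_{\sigma\in\Gal(FK_n/B)}(\sigma Q\otimes\sigma P-c\sigma P\otimes c\sigma Q)=0 .
\end{equation}

Let $(e_\alpha)$ and $(e_\alpha^*)$ be dual bases of $\rho$ and $\rho^\vee$. The tensor $\sum j(e_\alpha^*)\otimes i(e_\alpha)$ is $G_B$-invariant. Sum \eqref{tensor} over the pairs $P=i(e_\alpha)$, $Q=j(e_\alpha^*)$, and apply $c\otimes1$. We find
\begin{equation}\label{sym}
\sum_\alpha cj(e_\alpha^*)\otimes i(e_\alpha)=\sum_\alpha i(e_\alpha)\otimes cj(e_\alpha^*).
\end{equation}
It follows that $i$ and $cj$ have the same image. Since $i$ was arbitrary, Schur's lemma gives $m(\rho\otimes\chi)=1$.

By \eqref{sym}, the isomorphism $\iota:=i^{-1}cj\colon\rho^\vee\to\rho$ is symmetric. Since $\chi(cgc)=\chi(g)^{-1}$, it satisfies $\iota\,\rho^\vee(g)=\rho(cgc)\,\iota$. Its inverse is thus a symmetric form which makes $\rho$ conjugate-orthogonal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
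Every irreducible representation of $\Gal(FK_n/B)$ has the form $\rho\otimes\chi$, with $\rho$ an irreducible representation of $\Gal(F/B)$ and $\chi$ a character of $\Gal(K_n/K)$. Hence
$${\rm rank}_\Z\,E(FK_n)\le2\sum_{\rho,\chi}m(\rho\otimes\chi)\dim\rho .$$
Each multiplicity is finite by the Mordell--Weil theorem, so the first assertion follows from Theorem \ref{A}.

For the second, take $F=F_0B$. Then $c$ acts trivially on $\Gal(F/B)=\Gal(F_0/\Q)$, so conjugate-orthogonal representations are self-dual. A group of odd order has no nontrivial self-dual irreducible representation. Thus only finitely many twists with $\rho\ne1$ occur, and $E(FK_\infty)/E(BK_\infty)$ has finite rank. This group contains $E(F_0K_\infty)/E(K_\infty)$, because $F_0K_\infty\cap BK_\infty=K_\infty$.
\end{proof}

\begin{thebibliography}{BKNO}

\bibitem[AH]{AH} A. Agboola and B. Howard, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves II}, Math. Res. Lett. \textbf{12} (2005).

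\bibitem[Be]{Be} D. Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de th\'eorie des nombres, Paris 1980--81, Progr. Math. \textbf{22}, 1982.

\bibitem[BK]{BK} A. Burungale and Y. Kezuka, \emph{Rubin's conjecture at the prime 2}, arXiv:2612.05177.

\bibitem[BKNO]{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes}, arXiv:2608.06879.

\bibitem[BKO]{BKO} A. Burungale, S. Kobayashi and K. Ota, \emph{Rubin's conjecture on local units in the anticyclotomic tower at inert primes}, Ann. of Math. \textbf{194} (2021).

\bibitem[CC]{CC} F. Cherbonnier and P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. \textbf{133} (1998).

\bibitem[CFKS]{CFKS} J. Coates, T. Fukaya, K. Kato and R. Sujatha, \emph{Root numbers, Selmer groups, and non-commutative Iwasawa theory}, J. Algebraic Geom. \textbf{19} (2010).

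\bibitem[Co]{Co} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[FP]{FP} C. Fuchs and D. H. Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. \textbf{7} (2015).

\bibitem[Gr]{Gr} R. Greenberg, \emph{On the Birch and Swinnerton-Dyer conjecture}, Invent. Math. \textbf{72} (1983).

\bibitem[Gro]{Gro} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986).

\bibitem[Ho]{Ho} T. Honda, \emph{On the theory of commutative formal groups}, J. Math. Soc. Japan \textbf{22} (1970).

\bibitem[IP]{IP} A. Iovita and R. Pollack, \emph{Iwasawa theory of elliptic curves at supersingular primes over $\Z_p$-extensions of number fields}, J. reine angew. Math. \textbf{598} (2006).

\bibitem[Ka1]{Ka1} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, 1973.

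\bibitem[Ka2]{Ka2} N. Katz, \emph{Crystalline cohomology, Dieudonn\'e modules, and Jacobi sums}, in Automorphic forms, representation theory and arithmetic (Bombay, 1979), 1981.

\bibitem[Ko1]{Ko1} S. Kobayashi, \emph{Iwasawa theory for elliptic curves at supersingular primes}, Invent. Math. \textbf{152} (2003).

\bibitem[Ko2]{Ko2} S. Kobayashi, \emph{The $p$-adic Gross--Zagier formula for elliptic curves at supersingular primes}, Invent. Math. \textbf{191} (2013).

\bibitem[KL]{KL} D. Kundu and A. Lei, \emph{Mazur's growth number conjecture in the rank one case}, arXiv:2504.10761.

\bibitem[Ma]{Ma} B. Mazur, \emph{Modular curves and arithmetic}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983).

\bibitem[MT]{MT} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, in Arithmetic and geometry I, Progr. Math. \textbf{35}, 1983.

\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{On $p$-adic height pairings}, S\'eminaire de th\'eorie des nombres, Paris 1990--91, Progr. Math. \textbf{108}, 1993.

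\bibitem[Ro]{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem[Ru]{Ru} K. Rubin, \emph{Local units, elliptic units, Heegner points and elliptic curves}, Invent. Math. \textbf{88} (1987).

\bibitem[Sc]{Sc} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[Ta]{Ta} J. Tate, \emph{$p$-divisible groups}, Proceedings of a conference on local fields (Driebergen, 1966), Springer, 1967.

\bibitem[Va]{Va} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).

\end{thebibliography}

\end{document}
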